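\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\dtw}{\underline{d}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\de}{\partial}
\newcommand{\spinc}{spin$^c$~}
\newcommand{\wt}{\widetilde}
\newcommand{\Wh}{\mathrm{Wh}}

\title[Smooth concordance to homology boundary links]{Heegaard Floer homology and a gap between smooth and topological concordance to homology boundary links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every boundary link with at least two components is topologically concordant to a link that is not smoothly concordant to any homology boundary link. In particular, there are topologically slice links with this property. The obstruction is a genus bound from twisted correction terms, applied in larger and larger finite covers of the link exterior.
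\end{abstract}

\maketitle

\section{Introduction}

Let $L\subset S^3$ be an oriented link with $m$ components. It is a \emph{boundary link} if its components bound disjoint Seifert surfaces, and a \emph{homology boundary link} if $\pi_1(S^3\setminus L)$ surjects onto the free group $F_m$. The first condition implies the second, and the second forces all Milnor invariants to vanish. Two links are \emph{smoothly} (respectively, \emph{topologically}) \emph{concordant} if they cobound $m$ disjoint smooth (respectively, locally flat) annuli in $S^3\times[0,1]$.

Our aim is to show that the existence of a smooth concordance to a homology boundary link cannot be decided by topological concordance invariants.

\begin{thm}\label{t:main}
Every boundary link with at least two components is topologically concordant to a link that is not smoothly concordant to any homology boundary link.
\end{thm}

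The link is explicit, and a more precise statement is Theorem~\ref{t:precise} below. Starting from the unlink, we get the following.

\begin{cor}\label{c:slice}
For each $m\ge2$ there is a topologically slice $m$-component link that is not smoothly concordant to any homology boundary link.
\end{cor}

Cochran and Orr~\cite{CO} found the first links with vanishing Milnor invariants that are not concordant to boundary links. Their examples are homology boundary links, and this raised the question whether every link with vanishing Milnor invariants is concordant to a homology boundary link. Cha and Ko~\cite{ChaKo} obstructed concordance to homology boundary links whose pattern lies in a given finite list. Davis, Harvey and Park~\cite{DHP} proposed a further obstruction, and record the question as open.

The comparison between the two categories was taken up by Hedden, Livingston and Ruberman. They asked whether a link that is topologically concordant to a boundary link must be smoothly concordant to one, and gave topologically slice $2$-component counterexamples~\cite[Section 8]{HLR}. Theorem~\ref{t:main} settles the same question for homology boundary links, with no restriction on the pattern. It also produces a counterexample in the topological concordance class of \emph{every} boundary link with $m\ge 2$. Since our links have vanishing Milnor invariants, the question of the previous paragraph has a negative smooth answer for a reason that signatures, or any other topological concordance invariants, cannot see. We make no claim about its locally flat version.

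The method comes from work of Celoria and Golla~\cite{CG}. They delete a surface $\Sigma$ with trivial normal bundle from a semi-definite $4$-manifold, and compare the twisted correction terms~\cite{BG} of the old boundary with that of $\Sigma\times S^1$. This bounds from below the genus of a Seifert surface for one component in the complement of the other, across a concordance class. We turn this bound on the genus into an obstruction to existence. A homology boundary link has singular Seifert surfaces, and these lift, with unchanged genus, to all covers with monodromy a $2$-group. For our links, the lower bound for the genus of such a lift grows with the cover.

We use twisted correction terms, rather than ordinary ones, because the $3$-manifolds involved are finite covers built from an arbitrary boundary link. They have large first Betti number, and we know nothing else about their Floer homology. All we need is that their twisted correction terms are defined.

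Some other ingredients are borrowed. Covering links entered this subject in~\cite{CO}, and a recurrence in geometric progression, like ours, drives the computations in~\cite{CO, ChaKo}. The use of definite $4$-manifolds to discard unwanted companion knots follows Cochran, Harvey and Horn~\cite{CHH}. Stacking copies of a self-cobordism is a familiar device; compare~\cite{LR}.

\subsection*{Organisation of the paper}
In Section~\ref{s:prelim} we extract surfaces of bounded genus from a concordance to a homology boundary link. Section~\ref{s:hf} collects the input from Heegaard Floer homology, and Section~\ref{s:bound} contains the genus bound. The links and their covers are described in Section~\ref{s:links}, and Theorem~\ref{t:main} is proved in Section~\ref{s:proof}.

\subsection*{Notation}
Manifolds are compact, oriented and smooth, except in Lemma~\ref{l:top}. The genus of a disconnected surface is the sum of the genera of its components. We write $-K$ for the mirror of a knot $K$, and $K_{p,q}$ for its $(p,q)$-cable, where $p$ is the winding number. Longitudes of links in $S^3$ are Seifert longitudes.

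\section{Preliminaries}\label{s:prelim}

Let $E$ be the exterior of a link. A \emph{$2$-cover} of $E$ is a finite connected cover $\wt E$ whose monodromy group is a $2$-group. It need not be regular.

\begin{defi}
Suppose that all longitudes have trivial monodromy in the $2$-cover $\wt E$. We fill each boundary torus of $\wt E$ that covers its image with degree one along a lifted meridian. We fill every other boundary torus along a lifted longitude. The resulting closed manifold is the \emph{completion} of $\wt E$.
\end{defi}

By a \emph{core} we always mean the core $\kappa$ of a filling of the first kind. It has a meridian $\mu_\kappa\subset\de\wt E$, and it is framed by the lifted longitude.

\begin{prop}\label{p:surfaces}
Suppose that a link with exterior $E$ is smoothly concordant to a homology boundary link. Then longitudes have trivial monodromy in every $2$-cover of $E$, and there is an integer $c\ge1$ with the following property.

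Let $\wt E$ be any $2$-cover, $N$ its completion, and $\kappa_0$ a core. Then there are a rational homology cobordism $W$ from $N$ to $N$, a properly embedded surface $S\subset W$, and a class $\alpha\in H^1(\wt E;\Q)$ such that:
\begin{enumerate}
\item $S$ has genus at most $c$, and $\de S$ consists of at most $c$ longitudes of cores, in the incoming copy of $N$;
\item $S$ has a disjoint parallel copy whose boundary also consists of longitudes;
\item the signed number of longitudes of $\kappa$ in $\de S$ is $\alpha(\mu_\kappa)$, and $\alpha(\mu_{\kappa_0})\neq0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $E'$ be the exterior of the homology boundary link, and $\phi\colon\pi_1(E')\to F_m$ a surjection. It kills the longitudes (see~\cite{Hillman}). Hence it is induced by a map from $E'$ to a wedge of $m$ circles that factors, on each boundary torus, through the projection onto a meridian. The preimages of regular values, one in each circle, are disjoint surfaces $S_1,\dots,S_m$ whose boundary components are longitudes. Let $c$ bound their genera and their numbers of boundary components.

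The exterior $X$ of the concordance is a homology cobordism from $E$ to $E'$. It is a product along the boundary, and the product structure respects meridians and longitudes. By Stallings' theorem~\cite{Stallings}, the maps
\[
\pi_1(E)\to\pi_1(X)\leftarrow\pi_1(E')\to F_m
\]
induce isomorphisms on all lower central quotients. A finite $2$-group is nilpotent. Therefore $\wt E$ extends to a cover $\wt X$, whose other end $\wt E'$ is pulled back from a finite cover $\Gamma$ of the wedge. In particular, longitudes have trivial monodromy.

A $2$-cover is a composition of double covers, so the Gysin sequence gives $H_*(\wt X,\wt E;\Z/2)=0=H_*(\wt X,\wt E';\Z/2)$. The same then holds over $\Q$. Fill $\wt X$ with copies of $S^1\times D^2\times[0,1]$, with the slopes used for $N$. We get a rational homology cobordism $W_1$ from $N$ to the completion of $\wt E'$. Set $W=W_1\cup-W_1$, glued along the latter.

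Let $\mu'\subset\wt E'$ be the meridian corresponding to $\mu_{\kappa_0}$. Its image in the wedge is non-zero in homology, since $\phi$ is an isomorphism on $H_1$. So its image in $\Gamma$ crosses some edge $e$ with non-zero multiplicity. Over $e$ lies a homeomorphic lift $S_e$ of one of the $S_i$. Let $\alpha$ correspond, via $\wt X$, to the class dual to $S_e$. Cap with discs the components of $\de S_e$ that lie on longitudinally filled tori, and extend the others back to $N$ by product annuli. The result is $S$. The same procedure, applied to a parallel copy of $S_e$ in $\wt E'$, proves (2).
\end{proof}

\section{Heegaard Floer homology}\label{s:hf}

For a closed connected $3$-manifold $Y$ with a torsion \spinc structure $\ft$, let $\dtw(Y,\ft)$ be the twisted correction term of Behrens and Golla~\cite{BG}. It is convenient to shift it, and to work with
\[
\delta(Y,\ft)=\dtw(Y,\ft)+\tfrac12b_1(Y).
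\]
This is additive under connected sum. We drop $\ft$ when there is only one torsion \spinc structure.

\begin{thm}[{\cite[Proposition 4.1]{BG}}]\label{t:BG}
Let $(W,\fs)$ be a negative semi-definite \spinc cobordism from $(Y,\ft)$ to $(Y',\ft')$, where $\ft$ and $\ft'$ are torsion. If $H_1(Y;\Q)\to H_1(W;\Q)$ is injective, then
\[
c_1(\fs)^2+b_2^-(W)+4\delta(Y,\ft)\le4\delta(Y',\ft').
\]
\end{thm}

Let $V_0(K)=-\frac12d(S^3_1(K))$.

\begin{prop}[{\cite[Example 3.9 and Theorem 6.1]{BG}}]\label{p:values}
For a knot $K\subset S^3$ and a closed connected surface $\Sigma$ of genus $g$,
\[
\delta(S^3_0(K))=2V_0(-K),\qquad\delta(\Sigma\times S^1)=2\lceil g/2\rceil.
\]
\end{prop}

We estimate $V_0$ through the invariant $\Upsilon$ of~\cite{OSS}. It is additive under connected sum, and $\Upsilon_K(t)=\Upsilon_K(2-t)$. Moreover,
\begin{equation}\label{e:upsV}
-\Upsilon_K(t)\le2V_0(K).
\end{equation}
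This is immediate from Livingston's description of $\Upsilon$~\cite{Livingston}, since the degree $0$ homology of $CFK^\infty(K)$ is generated by a cycle in the region $i,j\le V_0(K)$.

\begin{thm}[Chen~\cite{Chen}]\label{t:Chen}
For coprime integers $p>0$ and $q$, and for $0\le t\le2/p$,
\[
\Upsilon_{K_{p,q}}(t)\le\Upsilon_K(pt)-\tfrac12(p-1)(q-1)t.
\]
\end{thm}

Let $\Wh$ be the positive untwisted Whitehead double of the right-handed trefoil. For the rest of the paper,
\[
J=-(\Wh\,\#\,\Wh).
\]
This knot has trivial Alexander polynomial, so it is topologically slice~\cite{FQ}. For a sign $\varepsilon=\pm1$, define
\[
K_1=J,\qquad K_{n+1}=J\,\#\,(K_n)_{2,\varepsilon}.
\]
All these knots are reversible, so their orientations play no role.

\begin{lemma}\label{l:growth}
For either sign, $V_0(-K_n)\ge(n+1)/3$.
\end{lemma}

\begin{proof}
Up to an acyclic summand, $\Wh$ has the knot Floer complex of the trefoil~\cite{HKL}. Hence $\Upsilon_{-J}(2/3)=-4/3$. By Theorem~\ref{t:Chen} and symmetry, every knot $K$ satisfies
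\[
\Upsilon_{K_{2,\pm1}}(2/3)\le\Upsilon_K(4/3)+\tfrac23=\Upsilon_K(2/3)+\tfrac23.
\]
By induction, $\Upsilon_{-K_n}(2/3)\le-\frac23(n+1)$. Now apply~\eqref{e:upsV}.
\end{proof}

\begin{lemma}\label{l:filling}
The manifold $S^3_0(J)$ bounds a $4$-manifold $A$ with intersection form $\langle-1\rangle^2$, such that $H_1(A)\cong\Z$ is generated by the meridian of $J$.
\end{lemma}

\begin{proof}
Changing two negative crossings, one in each clasp, unknots $J$. So $J$ bounds a null-homologous disc in the punctured $\overline{\mathbb{CP}}{}^2\#\overline{\mathbb{CP}}{}^2$; see~\cite[Section 3]{CHH}. Let $A$ be the exterior of this disc.
\end{proof}

\section{Bounds on the genus}\label{s:bound}

This section extends the shake genus bound from the appendix of~\cite{CG}, written with A.~S.~Levine. That bound corresponds to the case $M=S^3$ and $k=0$.

\begin{thm}\label{t:bound}
Let $M$ be a closed connected $3$-manifold, $K\subset S^3$ a knot, and $Z$ a connected cobordism from $M\sqcup S^3_0(K)$ to $M$. Assume that:
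\begin{enumerate}
\item[(a)] both inclusions of $M$ in $Z$ are isomorphisms on $H_1(\,\cdot\,;\Q)$;
\item[(b)] $H_2(Z;\Q)$ is spanned by $H_2(\de Z;\Q)$ and by pairwise orthogonal integral classes $e_1,\dots,e_k$ of square $-1$.
\end{enumerate}
Let $\Sigma\subset Z$ be a closed surface of genus $g$ with $\Sigma\cdot\Sigma=0$. If the meridian of $K$ bounds a rational $2$-chain $\gamma$ in $Z$ with $\gamma\cdot\Sigma\neq0$, then
\[
V_0(-K)\le\lceil g/2\rceil.
\]
\end{thm}

We first set up the cobordism to which Theorem~\ref{t:BG} will be applied. After tubing, we can assume that $\Sigma$ is connected. Let $Z_r$ be obtained by stacking $r$ copies of $Z$ along $M$. Its incoming boundary $Y_r$ consists of $M$ and $r$ copies of $S^3_0(K)$. Denote by $\Sigma_i$, $\gamma_i$ and $\nu_i$ the $i$-th copies of $\Sigma$, of $\gamma$ and of the meridian of $K$.

By (a) and the Mayer--Vietoris sequence, $H_1(M;\Q)\to H_1(Z_r;\Q)$ is an isomorphism, and $H_2(Z_r;\Q)$ is spanned by classes from the copies of $Z$. By (b), the intersection lattice of $Z_r$, modulo its radical, contains $\langle-1\rangle^{rk}$ with finite index. This sublattice is unimodular, so it is the whole lattice. In particular, $Z_r$ is negative semi-definite, and every class of square zero lies in the radical. This applies to each $[\Sigma_i]$.

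Let $Z_r'$ be the complement in $Z_r$ of open tubular neighbourhoods of the $\Sigma_i$. We regard the $r$ new boundary components, each a copy of $\Sigma\times S^1$, as outgoing.

\begin{lemma}\label{l:inj}
The map $H_1(Y_r;\Q)\to H_1(Z_r';\Q)$ is injective.
\end{lemma}

\begin{proof}
Suppose that $a+\sum a_i[\nu_i]$ is in the kernel, with $a\in H_1(M;\Q)$. Each $\nu_i$ bounds in $Z_r$, while $H_1(M;\Q)$ injects there, so $a=0$. Thus $\sum a_i\nu_i$ bounds a chain $\beta$ that misses all the $\Sigma_i$. The cycle $\sum a_i\gamma_i-\beta$ has intersection number $a_i(\gamma\cdot\Sigma)$ with $\Sigma_i$. Since $[\Sigma_i]$ is in the radical, $a_i=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:bound}]
Consider the homomorphism $H_2(Z_r)\to\Z$ that vanishes on the radical and sends each copy of each $e_j$ to $1$. It is characteristic, so it is the evaluation of $c_1(\fs)$ for some \spinc structure $\fs$. Classes carried by $\de Z_r'$ have square zero, hence $\fs$ is torsion on $\de Z_r'$. All classes are orthogonal to the $\Sigma_i$, so $H_2(Z_r';\Q)$ surjects onto $H_2(Z_r;\Q)$. It follows that
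\[
c_1(\fs|_{Z_r'})^2+b_2^-(Z_r')=-rk+rk=0.
\]

Drill out arcs from $Z_r'$, so as to replace each end by the connected sum of its components. Lemma~\ref{l:inj} lets us apply Theorem~\ref{t:BG}. With Proposition~\ref{p:values}, we get
\[
\delta(M,\ft)+2r\,V_0(-K)\le\delta(M,\ft')+2r\lceil g/2\rceil
\]
for some torsion \spinc structures $\ft$ and $\ft'$ on $M$. These may depend on $r$, but there are only finitely many of them. Divide by $r$, and let $r$ tend to infinity.
\end{proof}

\section{The links and their covers}\label{s:links}

Fix a boundary link $L=L_1\cup\dots\cup L_m$ with $m\ge2$, and disjoint Seifert surfaces $G_1,\dots,G_m$ of genus at most $h$. A path in the exterior of $L$ \emph{reads} a word in $F_m$, which records its signed intersections with these surfaces. We call $x$ and $y$ the generators corresponding to $G_1$ and $G_2$. Fix also a ball $B$ disjoint from the surfaces.

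\subsection{The construction}
We build a $2$-component link $U\cup R$ in the complement of $L$, in three steps.

\emph{Step 1.} Let $U\subset B$ be an unknot, with three consecutive parallel meridian discs $D_1,D_2,D_3$ in $B$. Join $D_1$ to $D_2$ by a short half-twisted band, and call the resulting disc $D_{12}$. The link $U\cup\de D_{12}$ is the torus link $T_{2,\pm4}$. Thus $U$ is the $(2,\varepsilon)$-cable pattern in the complement of $\de D_{12}$, for a sign $\varepsilon$ that we now fix. Join $D_2$ to $D_3$ by a short flat band $b$. The disc $D_{12}\cup b\cup D_3$ meets $U$ with signs $+,+,-$. The loops around $D_2$ and $D_3$ cancel by an isotopy, so the boundary of this disc is a meridian of $U$.

\emph{Step 2.} By an isotopy in $S^3\setminus U$, pull the middle of $b$ out of $B$ and push it twice across $L_2$. We arrange that $b\setminus B$ is a single band, whose core, oriented from $D_2$ to $D_3$, reads $y^2$.

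\emph{Step 3.} Take two meridian discs $C$ and $C'$ of $L_1$. Drag them along arcs, away from $B\cup b$, until their boundaries meet at one point near $B$. Choose the arcs so that, based at this point, $\de C$ reads $x$ and $\de C'$ reads $x'=yxy^{-1}$. Plumb two thin annuli, with cores $\de C$ and $\de C'$ and perpendicular to the discs, to get a punctured torus $T$ with caps $C$ and $C'$ on opposite sides. Join $D_1$ to $T$ by a band $b'$ that crosses $\de B$ once and misses the surfaces $G_i$. We attach it at a point from which $\de T$ reads $xx'x^{-1}x'^{-1}$. Set
\[
R=\de\,(D_{12}\cup b\cup D_3\cup b'\cup T).
\]

Compressing $T$ along $C$ or along $C'$ gives two discs $\Delta$ and $\Delta'$ with boundary $R$. Each meets $L$ in two points of $L_1$, with opposite signs. Both lie in a regular neighbourhood of $D_{12}\cup b\cup D_3\cup b'\cup T\cup C\cup C'$, which is a ball disjoint from $L_2$. The compressed torus misses $U$, so $R$ is still isotopic in $S^3\setminus U$ to a meridian of $U$.

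Tie the knot $J$ into a small arc of $U$, away from these discs, and call the result $U_J$. As $R$ is a meridian of $U_J$, the $0$-surgery on $U_J\cup R$ is $S^3$. We let $L(J)$ be the image of $L$ in this copy of $S^3$. Both $U_J$ and $R$ have linking number zero with each $L_i$, so the surgery preserves longitudes.

\begin{lemma}\label{l:top}
The links $L$ and $L(J)$ are topologically concordant.
\end{lemma}

\begin{proof}
The knot $U_J\subset S^3\times\{1\}$ bounds a locally flat disc in $B\times(0,1]$. Remove a tubular neighbourhood of this disc from $S^3\times[0,1]$, and attach a $0$-framed $2$-handle along $R$. Since $R$ is a meridian of $U_J$, the handle fills the neighbourhood back in, and the result is homeomorphic to $S^3\times[0,1]$. It contains $L\times[0,1]$, which runs from $L$ to $L(J)$.
\end{proof}

Theorem~\ref{t:main} therefore follows from the next statement.

\begin{thm}\label{t:precise}
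The link $L(J)$ is not smoothly concordant to any homology boundary link.
\end{thm}

\subsection{The covers}
Fix $\ell\ge3$. Free groups are residually finite $2$-groups. So there is a finite $2$-group $Q$, generated by $s$ and $t$, in which no non-empty reduced word of length less than $\ell$ is trivial. Let $F_m$ act on the right on $\Omega=Q\times\{0,1\}$ by
\[
(q,0)x=(qt,0),\quad(q,1)x=(q,1),\quad(q,0)y=(q,1),\quad(q,1)y=(qs,0),
\]
with the other generators acting trivially. The action is transitive, and its image lies in the wreath product $Q\wr\Z/2$. Hence it defines a $2$-cover of the exterior of $L$. Let $M$ be its completion. We write $(q,i)s=(qs,i)$, which is the action of $y^2$.

The cores lying over $L_1$ correspond to the fixed points $(q,1)$ of $x$. We call them $\kappa_q$, and their meridians $\mu_q$. The surfaces $G_i$ lift homeomorphically. Thus the cores in $M$ bound disjoint surfaces of genus at most $h$, which induce their framings.

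The element $x$ fixes $Q\times\{1\}$ pointwise, and $x'$ fixes $Q\times\{0\}$ pointwise. So they commute as permutations, and $R$ has trivial monodromy. Denote the lifts of $B$, $U_J$ and $R$ by $B_\omega$, $U_\omega$ and $R_\omega$, for $\omega\in\Omega$. Here $R_\omega$ is the lift that runs along the copy of $D_{12}$ in $B_\omega$. Doing $0$-surgery on all the $U_\omega$ and $R_\omega$ produces a $2$-cover $\wt E$ of the exterior of $L(J)$. Its completion $N$ is obtained from $M$ by the same surgery, and it has the same cores.

\begin{lemma}\label{l:discs}
The knots $R_\omega$ bound pairwise disjoint discs $\Delta_\omega\subset M$, which induce their framings. The disc $\Delta_\omega$ meets $U_\omega$ twice positively, meets $U_{\omega s}$ once negatively, and misses the other lifts of $U_J$. The disc $\Delta_{(q,0)}$ meets $\kappa_q$ and $\kappa_{qt}$ once each, with opposite signs, and misses the other cores.
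\end{lemma}

\begin{proof}
The disc $\Delta'$ contains two copies of $C'$, joined by a strip that reads $x$. Start at $(q,0)$. The boundaries of these two copies then lift to loops, based at $(q,0)$ and at $(qt,0)$, which are meridians of $\kappa_q$ and $\kappa_{qt}$. So $\Delta'$ lifts to a disc in $M$, and this is $\Delta_{(q,0)}$. In the same way $\Delta$ lifts starting at $(q,1)$, and this is $\Delta_{(q,1)}$.

Different lifts of one embedded disc are disjoint. To compare a lift of $\Delta$ with a lift of $\Delta'$, use the equivariant projection $\Omega\to\{0,1\}$, which maps them to the double cover of $S^3\setminus L_2$. The ball containing $\Delta\cup\Delta'$ has two disjoint lifts there, and our two discs land in different ones. Finally, the intersections with the lifts of $U_J$ are as stated because $b$ reads $y^2$.
\end{proof}

Let $\eta_\omega$ be the meridian of $U_\omega$, and abbreviate $\eta_{(q,0)}$ to $\eta_q$. Puncture the discs $\Delta_\omega$, and cap them off in the surgery tori of the $R_\omega$. This shows that in $H_1(\wt E)$ each class $2\eta_\omega-\eta_{\omega s}$ is a combination of meridians of cores, and that
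\begin{equation}\label{e:relation}
2\eta_q-\eta_{qs}=\pm(\mu_q-\mu_{qt}).
\end{equation}
A permutation matrix does not have $2$ as an eigenvalue, so
\begin{equation}\label{e:invertible}
\text{the map }\eta_\omega\mapsto2\eta_\omega-\eta_{\omega s}\text{ is an automorphism of }\Q^\Omega.
\end{equation}

The next lemma is the reason for using a non-abelian free group. It is a quantitative form of the fact that $2-s$ and $1-t$ have no non-zero common multiple in the group algebra of the free group.

\begin{lemma}\label{l:support}
Let $\alpha\in H^1(\wt E;\Q)$, and suppose that $\alpha(\mu_q)$ is non-zero for at least one and at most $c$ elements $q$. Then $\alpha(\eta_q)\neq0$ for at least $\ell-c$ elements $q$.
\end{lemma}

\begin{proof}
In the Cayley graph of $(Q;s,t)$, give weight $\alpha(\eta_q)$ to the $s$-edge ending at $q$, and weight $\alpha(\mu_q)$ to the $t$-edge ending at $q$. By~\eqref{e:relation}, the four weights at each vertex satisfy a linear relation with all coefficients non-zero. So the edges of non-zero weight form a non-empty finite graph with no vertex of valence one. This graph contains a cycle, which has at least $\ell$ edges. At most $c$ of them are $t$-edges.
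\end{proof}

\section{Proof of the main theorem}\label{s:proof}

We keep the notation of the previous section. The plan is to find a long run of knots $U_\omega$ that the surface of Proposition~\ref{p:surfaces} detects, to merge them into a single knot, and to apply Theorem~\ref{t:bound}. The merging is done by the following lemma, whose proof we postpone.

\begin{lemma}\label{l:chain}
Let $2\le n<\ell$ and $q\in Q$, and set $\omega_k=(qs^{k-1},0)$. A regular neighbourhood $\mathcal B$ of
\[
B_{\omega_1}\cup\Delta_{\omega_1}\cup B_{\omega_2}\cup\dots\cup\Delta_{\omega_{n-1}}\cup B_{\omega_n}
\]
is a ball in $M$, disjoint from the other balls $B_\omega$. The $0$-surgery on the link
\[
U_{\omega_1}\cup R_{\omega_1}\cup U_{\omega_2}\cup\dots\cup R_{\omega_{n-1}}\cup U_{\omega_n}\subset\mathcal B
\]
replaces $\mathcal B$ with a punctured copy of $S^3_0(K_n)$, in which $\eta_q$ is the meridian of $K_n$.
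\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t:precise}]
Suppose that $L(J)$ is smoothly concordant to a homology boundary link, and let $c$ be the constant of Proposition~\ref{p:surfaces}. Choose $n\ge2$ with
\begin{equation}\label{e:choice}
\frac{n+1}3>\left\lceil\frac{c(h+1)}2\right\rceil,
\end{equation}
and build the covers above with $\ell=2cn+3$. Apply the proposition to $\wt E$ and to a core over $L_1$, obtaining $W$, $S$ and $\alpha$. Let $P$ be the set of cores that have a longitude in $\de S$. It has at most $c$ elements.

\smallskip
\emph{Choosing the run.} Call $q\in Q$ \emph{bad} if $\kappa_q$ or $\kappa_{qt}$ belongs to $P$. There are at most $2c$ bad elements. So there are at most $2c(n-1)$ elements $q$ for which one of $q,qs,\dots,qs^{n-2}$ is bad. By Lemma~\ref{l:support}, $\alpha(\eta_q)\neq0$ for at least $\ell-c>2c(n-1)$ elements $q$. We can therefore fix $q$ such that
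\[
\alpha(\eta_q)\neq0\quad\text{and none of }q,qs,\dots,qs^{n-2}\text{ is bad}.
\]
Let $\mathcal B$ be the corresponding ball from Lemma~\ref{l:chain}. By Lemma~\ref{l:discs}, it misses every core in $P$.

\smallskip
\emph{Two cobordisms.} Start with $M\times[0,1]$. At $\mathcal B\times\{1\}$, form the boundary connected sum with $S^3_0(K_n)\times[0,1]$, along its outgoing end. At each remaining ball $B_\omega\times\{1\}$, form the boundary connected sum with the manifold $A$ of Lemma~\ref{l:filling}. The outgoing boundary is now the surgery on all the $U_\omega$ and on $R_{\omega_1},\dots,R_{\omega_{n-1}}$. Attach $0$-framed $2$-handles along the remaining $R_\omega$. We obtain a cobordism $Z^+$ from $M\sqcup S^3_0(K_n)$ to $N$.

Before this last step, the first rational homology is the direct sum of $H_1(M;\Q)$ and of the quotient of $\Q^\Omega$ by the classes of $R_{\omega_1},\dots,R_{\omega_{n-1}}$. The class of $R_\omega$ is $2\eta_\omega-\eta_{\omega s}$. By~\eqref{e:invertible}, the remaining attaching circles form a basis of the second summand. So the $2$-handles kill this summand, and they do not change $H_2(\,\cdot\,;\Q)$. Thus $H_1(M;\Q)\to H_1(Z^+;\Q)$ is an isomorphism. Moreover, $H_2(Z^+;\Q)$ is spanned by classes from the incoming boundary and by the orthogonal classes of square $-1$ from the copies of $A$.

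For the second cobordism, start again with $M\times[0,1]$. By Lemma~\ref{l:discs}, the $R_\omega$ form a $0$-framed unlink, so we can treat them as dotted circles, that is, as $1$-handles. Attach $0$-framed $2$-handles along all the $U_\omega$. This gives a cobordism $Z^-$ from $M$ to $N$, which is a rational homology cobordism by~\eqref{e:invertible}. In particular, $b_1(N)=b_1(M)$. Loops in $M$ can be pushed off the surgery link, so $H_1(N;\Q)\to H_1(Z^+;\Q)$ is onto, and hence it is an isomorphism too.

Now let
\[
Z=Z^+\cup_NW\cup_N(-Z^-).
\]
This is a cobordism from $M\sqcup S^3_0(K_n)$ to $M$. The last two pieces are rational homology cobordisms, so $Z$ satisfies conditions (a) and (b) of Theorem~\ref{t:bound}.

\smallskip
\emph{The surface.} The cores in $P$ avoid all the regions along which we modified $M\times\{1\}$ to build $Z^+$. Push their Seifert surfaces into the interior of $M\times[0,1]$. They become disjoint surfaces in $Z^+$, of genus at most $h$, bounded by the same cores in $N$. Cap off the components of $\de S$ with parallel copies of these surfaces. We get a closed surface $\Sigma\subset Z$ of genus at most $c+ch$. The parallel copy of $S$ can be capped off disjointly in the same way, so $\Sigma\cdot\Sigma=0$.

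By~\eqref{e:invertible} and the relations preceding it, in $H_1(\wt E;\Q)$ we can write $\eta_q=\sum_\kappa\lambda_\kappa\mu_\kappa$, summing over the cores. Hence $\eta_q$ bounds a rational $2$-chain in $N$ whose intersection number with $\kappa$ is $\lambda_\kappa$. Extend it by a product annulus to the incoming copy of $S^3_0(K_n)$. This annulus misses $\Sigma$, and we get a chain $\gamma$ bounded by the meridian of $K_n$. The surface $\Sigma$ crosses the outgoing boundary of $Z^+$ transversely along $\de S$, so
\[
\pm\,\gamma\cdot\Sigma=\sum_\kappa\lambda_\kappa\,\alpha(\mu_\kappa)=\alpha(\eta_q)\neq0.
\]

Lemma~\ref{l:growth} and Theorem~\ref{t:bound} now give
\[
\frac{n+1}3\le V_0(-K_n)\le\left\lceil\frac{c(h+1)}2\right\rceil,
\]
which contradicts~\eqref{e:choice}.
\end{proof}

It remains to prove the lemma.

\begin{proof}[Proof of Lemma~\ref{l:chain}]
The $\omega_k$ are distinct, because $n<\ell$. To lighten the notation, write $B_k$, $U_k$, $R_k$ and $\Delta_k$ for the objects indexed by $\omega_k$.

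The disc $\Delta_k$ meets the lifts of $B$ in two subdiscs. One lies in $B_k$ and contains $D_{12}$, and the other lies in $B_{k+1}$ and contains $D_3$. The rest of $\Delta_k$ consists of a band joining these two balls, and of a disc attached to $\de B_k$ along an arc. So the union in the statement is a row of balls joined by bands, with some flaps attached, and $\mathcal B$ is a ball. Since we only consider the stated sublink, we can retract the flaps.

We cancel components starting from the far end. Suppose that $U_{k+1}$ is the last component left, and that it is a $0$-framed knot of type $K_{n-k}$ in $B_{k+1}$, with $D_3$ as a meridian disc. This holds initially, with $k=n-1$. The disc $\Delta_k$ meets $U_{k+1}$ once. Its only other intersections with the link are the two strands of $U_k$ that pass through $D_{12}$.

Slide these two strands over $U_{k+1}$, along $\Delta_k$. Then $R_k$ is a $0$-framed meridian of $U_{k+1}$, and the pair can be erased. The net effect is to tie the two strands, with no twisting, into the knot $K_{n-k}$. By Step~1 of the construction, and because $U_k$ carries a local copy of $J$, it becomes
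\[
J\,\#\,(K_{n-k})_{2,\varepsilon}=K_{n-k+1}.
\]
Its framing is still $0$, since $U_{k+1}$ is $0$-framed and unlinked from $U_k$. After retracting $B_{k+1}$ along the band, this knot lies in $B_k$, and the copy of $D_3$ in $B_k$ is still a meridian disc for it. So the induction continues. At the end only $U_1$ is left. It is a $0$-framed copy of $K_n$, with meridian $\eta_q$.
\end{proof}

We note that Proposition~\ref{p:surfaces} only uses the fact that the exterior of the concordance is a homology cobordism. Thus Theorem~\ref{t:precise} also excludes smooth concordances in integral homology cobordisms, to homology boundary links in any homology sphere.

\end{document}
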